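\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bba}{\mathbf{a}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Nk}{\mathcal{N}}
\newcommand{\Fk}{\mathcal{F}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dens}{dens}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title{H\"older continuity of complex Bernoulli convolutions}
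\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Bernoulli convolutions, complex as well as real, have a H\"older continuous density for almost every parameter in the entire supercritical region, and we bound the Hausdorff dimension of the exceptional set. In particular, the attractor of $(\lam z-1,\lam z+1)$ has nonempty interior for almost every $\lam$ with $2^{-1/2}<|\lam|<1$. The results extend to arbitrary digits and weights, and to convolutions of self-similar measures.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

For $\lam\ne0$ in the open unit disk $\D$, let $\nu_\lam$ be the law of $\sum_{n\ge0}\pm\lam^n$ with independent fair signs, and let $A_\lam$ be its support. For real $\lam$ these are the \emph{Bernoulli convolutions} studied by Erd\H{o}s \cite{Erdos39,Erdos40}. Their supercritical parameter region is $(1/2,1)$. Solomyak \cite{Solomyak95} found that $\nu_\lam$ has an $L^2$ density for almost every $\lam$ in this interval. After work in \cite{PeresSchlag00,Hochman14,Shmerkin14,SS16a}, Shmerkin \cite{Shmerkin19} showed that the density is in every $L^q$, $q<\infty$, apart from a zero-dimensional set of parameters.

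For non-real $\lam$ the measure lives in the plane, and the supercritical region is
\[
U=\{\lam\in\C\setminus\R:\ 2^{-1/2}<|\lam|<1\}.
\]
Solomyak and Xu \cite{SolomyakXu03} obtained almost sure absolute continuity in a part of $U$. The whole region was first treated by Shmerkin and Solomyak, whose theorem was later sharpened by Corso and Shmerkin.

\begin{thm}[{\cite[Theorem A]{SS16b}, \cite[Corollary 1.14]{CorsoShmerkin}}]\label{thm:known}
For $\lam\in U$ outside a set of zero Hausdorff dimension, $\nu_\lam$ has a density in $L^q$ for some $q>1$. If moreover $\arg\lam\notin\pi\Q$, then every finite $q$ is allowed.
\end{thm}

Much less is known about continuity of the density. It is obtained by writing $\nu_\lam$ as the convolution of two scaled copies of $\nu_{\lam^2}$, both in $L^2$, and this requires $\lam^2$ to be supercritical. So continuity is known for typical $\lam>2^{-1/2}$ on the line \cite[Theorem 1.3]{Shmerkin19}, and for typical $|\lam|>2^{-1/4}$ in the plane. See Kittle and Kogler \cite{KittleKogler} for a recent account, and for explicit real examples close to $1$. The same threshold appears in the theorem of Hare and Sidorov \cite{HareSidorov} that $A_\lam$ has nonempty interior for all non-real $\lam$ with $|\lam|>2^{-1/4}$. Below these thresholds, to our knowledge, it was not known whether the density is typically bounded, or whether the planar set $A_\lam$ typically has an interior point. Our first result removes the thresholds.

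\begin{mainthm}\label{thm:A}
\begin{enumerate}
\item[(i)] For Lebesgue almost every $\lam\in U$, the measure $\nu_\lam$ has a H\"older continuous density, and so $A_\lam$ is the closure of its interior. More precisely, for $2^{-1/2}<r\le 2^{-1/4}$,
\[
\dim_H\{\lam\in U:\ |\lam|\ge r,\ \nu_\lam\text{ has no H\"older density}\}\le 4-\frac{\log2}{\log(1/r)}.
\]
\item[(ii)] For Lebesgue almost every $\lam\in(1/2,1)$, the measure $\nu_\lam$ has a H\"older continuous density. More precisely, for $1/2<r\le 2^{-1/2}$,
\[
\dim_H\{\lam\in[r,1):\ \nu_\lam\text{ has no H\"older density}\}\le 2-\frac{\log2}{\log(1/r)}.
\]
\end{enumerate}
\end{mainthm}

\begin{rems}
\begin{enumerate}
\item The H\"older exponent depends on $\lam$ and is not explicit. Exceptions do occur, for instance reciprocals of real and complex Pisot numbers \cite{Erdos39,SolomyakXu03}.
\item Both bounds decrease to $0$ as $r$ reaches the old threshold. We have not been able to show that the exceptional set is zero-dimensional in the whole range; see Section \ref{subsec:zero}.
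\item Along the way we remove the condition $\arg\lam\notin\pi\Q$ from Theorem \ref{thm:known}; see Proposition \ref{prop:typical} and Lemma \ref{lem:Lq}.
\end{enumerate}
\end{rems}

Theorem \ref{thm:A} is a special case of a result for arbitrary digits and weights. Let $\K$ be $\R$ or $\C$, and put $d=\dim_\R\K$. Let $\Lambda$ be a finite set with $\#\Lambda\ge2$, and let $\mathcal P_\Lambda$ be the set of positive probability vectors on it. For $\bba\in\K^\Lambda$ and $p\in\mathcal P_\Lambda$, denote by $\nu^p_{\lam,\bba}$ the self-similar measure of the IFS $(\lam z+a_i)_{i\in\Lambda}$ with weights $p$. It is the law of $\sum_{n\ge 0}\lam^na_{W_n}$, where the letters $W_n$ are independent with law $p$. Set
\[
s_\infty(\lam,p)=\frac{\log\max_ip_i}{\log|\lam|}.
\]
The parameter space $\Omega$ will be $(0,1)$ if $\K=\R$. If $\K=\C$, it will be $\D\setminus\R$ when all the $a_i$ are real, and $\{\lam\in\D\setminus\R:\arg\lam\notin\pi\Q\}$ otherwise.

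\begin{mainthm}\label{thm:B}
Fix $\bba\in\K^\Lambda$ with distinct entries. For every $s\in(d,2d]$ there is a set $E_s$ with $\dim_HE_s\le 2d-s$, such that $\nu^p_{\lam,\bba}$ has a H\"older continuous density whenever $\lam\in\Omega\setminus E_s$ and $s_\infty(\lam,p)\ge s$.

In particular, for almost every $\lam\in\Omega$ the density is H\"older continuous for all $p\in\mathcal P_\Lambda$ with $\max_ip_i<|\lam|^d$.
\end{mainthm}

\begin{rems}
\begin{enumerate}
\item The range of $p$ is optimal up to its boundary. Some ball of radius $O(|\lam|^n)$ has mass at least $(\max_ip_i)^n$, so there is never a bounded density if $\max_ip_i>|\lam|^d$.
\item Rational arguments have to be excluded for general digits. Take $\lam=ir$ with $0<r<1/2$, and the digits $1,\dots,m,i,\dots,mi$ with equal weights. A strip of width $O(r^n)$ around $\R$ has mass at least $2^{-n}$. Hence there is no bounded density, although $s_\infty\to\infty$ as $m\to\infty$.
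\end{enumerate}
\end{rems}

There is a similar statement for convolutions, to be compared with \cite[Theorem C]{SS16b}. Write $S_t(z)=tz$.

\begin{mainthm}\label{thm:C}
Let $\lam\in(0,1)$ if $\K=\R$, and let $\arg\lam\notin\pi\Q$ if $\K=\C$. Assume that $(\lam z+a_i)_{i\in\Lambda}$ satisfies the open set condition. For every $s\in(d,2d]$ there is a set $E_s$ with $\dim_HE_s\le2d-s$, such that $\nu^p_{\lam,\bba}*S_t\nu^p_{\lam,\bba}$ has a H\"older continuous density whenever $t\in\K\setminus E_s$ and $2s_\infty(\lam,p)\ge s$.
\end{mainthm}

As in \cite{Shmerkin14,SS16a,SS16b}, we split the random series in two, so that the measure becomes a convolution $\mu*\eta$ with $\mu$ still supercritical. In those papers the smoothing comes from the Fourier decay of $\eta$. Here we show that, for typical parameters, $\mu$ is so close to being H\"older that convolution with \emph{any} measure of positive Frostman exponent makes it so.

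To state this, put $\N=\{0,1,\dots\}$ and
\[
\dim_\infty\eta=\sup\{\alpha:\ \eta(B(x,\delta))=O(\delta^\alpha)\text{ uniformly in }x\}.
\]
A set $J\subset\N$ is \emph{$K$-periodic} if it is a union of residue classes modulo $K$. Its density is denoted $\dens(J)$, and $\nu^J$ denotes the law of $\sum_{n\in J}\lam^na_{W_n}$. Let $(\lam(t),\bba(t))$ depend $\K$-analytically on $t$ in an open subset of $\K$, with $0<|\lam(t)|<1$, and write $\mu^p_t=\nu^p_{\lam(t),\bba(t)}$. We call a pair $(t_0,p)$ \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] The additive group $\Gamma$ generated by the vectors $(g(t_0),g'(t_0))$, where $g=\lam^n(a_i-a_j)$, $n\in\N$, $i,j\in\Lambda$, spans $\K^2$ over $\R$. If $\K=\C$, then also $\lam(t_0)\notin\R$.
\item[(R2)] There are $\eps_0>0$ and arbitrarily large $K$ such that, at the parameter $(t_0,p)$, every $K$-periodic $J$ with $\dens(J)\ge1-\eps_0$ gives a measure $\nu^J$ with a density in $\bigcap_{q<\infty}L^q$.
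\end{enumerate}

\begin{mainthm}\label{thm:D}
For every $\alpha\in(0,d)$ there is a set $E$ with $\dim_HE\le d-\alpha$ and the following property. If $(t,p)$ is regular, $t\notin E$, and $\eta$ is a compactly supported probability measure on $\K$ with $\dim_\infty\eta>\alpha$, then $\mu^p_t*\eta$ has a H\"older continuous density.
\end{mainthm}

The proof estimates a high even moment of the Littlewood--Paley pieces of $\mu_t^p$, jointly in space and in the parameter. Second moments of this kind were used by Peres and Schlag \cite{PeresSchlag00}. Each word contributes a wave packet that moves as $t$ varies. A tuple of packets contributes to the moment only if their positions agree and the signed sum of their velocities vanishes. We show that such tuples are as rare as possible, and iterate over scales. The iteration is in the spirit of Tsujii's count of tangencies \cite{Tsujii01} and of decoupling \cite{BourgainDemeter}. No transversality condition is needed. Condition (R2) is checked in Section \ref{sec:proofs}, using the $L^q$-dimension theorems of \cite{Shmerkin19,CorsoShmerkin} and the Fourier decay results of \cite{Shmerkin14,SS16a,SS16b}.

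\section{Moment estimates: Proof of Theorem \ref{thm:D}}

Write $\la z,z'\ra=\Re(z\overline{z'})$. For a finite or infinite word $w$, let $X_t(w)=\sum_n\lam(t)^na_{w_n}(t)$. A finite word $v$ has length $|v|$, cylinder $[v]$ and weight $p_v=\prod_n p_{v_n}$.

Fix a regular pair $(t_0,p_0)$. Let $W,W^1,W^2,\dots$ be independent words with law $\PP=p_0^\N$, and put
\[
X=X_{t_0},\quad Y=\partial_tX_t|_{t_0},\quad\lam=\lam(t_0),\quad r=|\lam|,\quad\chi=\log\tfrac1r,\quad\kappa=\lam'(t_0)/\lam.
\]
Let $R\ge1$ be an upper bound for $|X|$, $|Y|$ and $|\kappa|$. If $|u|=m$, then
\begin{equation}\label{eq:ss}
\begin{aligned}
X(uw)&=X(u)+\lam^mX(w),\\
Y(uw)&=Y(u)+\lam^mY(w)+m\kappa\,(X(uw)-X(u)).
\end{aligned}
\end{equation}
Thus $X$ varies by $O(r^m)$ on $[u]$, and $Y$ by $O(mr^m)$. By H\"older's inequality, the measures in (R2) have $\dim_\infty\nu^J=d$. In particular,
\begin{equation}\label{eq:frost}
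\sup_x\PP(|X-x|\le\delta)\le\delta^{d-o(1)}\qquad(\delta\to0).
\end{equation}

For a Schwartz function $\Psi$ on $\K$, write $\Psi_T(x)=T^d\Psi(Tx)$. If a probability measure satisfies $\mu(B(x,\delta))=O(\delta^\alpha)$ uniformly in $x$, then
\begin{equation}\label{eq:LP}
\|\mu*|\Psi_T|\|_1=O(1),\qquad\|\mu*|\Psi_T|\|_\infty=O(T^{d-\alpha})\qquad(T\ge1).
\end{equation}
Fix a Schwartz function $\psi$ such that $\widehat\psi$ is supported in $\{1/2\le|\xi|\le2\}$ and $\sum_{j\in\mathbb Z}\widehat\psi(2^{-j}\xi)=1$ for $\xi\ne0$. Recall that $\mu$ has a H\"older continuous density if $\|\mu*\psi_T\|_\infty=O(T^{-\gamma})$ for some $\gamma>0$ as $T=2^j\to\infty$.

\begin{prop}\label{prop:moment}
Given $\eps>0$, there are arbitrarily large $q$ for which one can find a ball $B$ centred at $t_0$, a neighbourhood $\Nk$ of $p_0$, and $C>0$, such that
\[
\int_B\|\mu_t^p*\psi_T\|_q^q\,dt\le C\,T^{-d+\eps}\qquad\text{for all }T\ge2,\ p\in\Nk.
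\]
\end{prop}

We first explain how this gives the theorem.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Fix a small $\eps>0$, and apply the proposition with $q>d/\eps$. Put $N_T(t,p)=\|\mu_t^p*\psi_T\|_q$.

\emph{A uniform Frostman bound.} After shrinking $B$ and $\Nk$, the following holds. If $t\in B$ and the letters are independent, with possibly different laws in $\Nk$, then the law $\mu$ of $X_t$ satisfies
\begin{equation}\label{eq:unif}
\mu(B(x,\delta))\le C\delta^{d-\eps}.
\end{equation}
Indeed, by \eqref{eq:frost} there is $L$ such that, for every $x'$, the cylinders of length $L$ meeting $\{|X-x'|\le3r^L\}$ have total $\PP$-measure at most $r^{(d-\eps/2)L}$. Shrink $B$ and $\Nk$ so that $|X_t-X|\le r^L$ and $|\lam(t)|^L\le2r^L$, and so that these cylinders have total measure at most $|\lam(t)|^{(d-\eps)L}$ for all the product laws considered. If $|X_t(w)-x|\le|\lam(t)|^{nL}$, then each of the first $n$ blocks of length $L$ in $w$ belongs to such a family, with $x'$ determined by the preceding blocks. This proves \eqref{eq:unif}.

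\emph{Dependence on the parameters.} By \eqref{eq:LP} and \eqref{eq:unif}, $\|\mu*|\Psi_T|\|_q=O(T^\eps)$ for these measures $\mu$. Since $\partial_tX_t$ is bounded, $N_T$ is $O(T^{1+\eps})$-Lipschitz in $t$.

Now change the law of the $n$-th letter from $p$ to $p'$. This changes $\mu$ by $\sum_i(p'_i-p_i)\mu_{n,i}$, where $\mu_{n,i}\le C\mu$ is the conditional law given that this letter is $i$. The $\mu_{n,i}$ are translates of each other by $O(|\lam(t)|^n)$. So $\mu*\psi_T$ changes in $L^q$ by $O(|p-p'|\,T^\eps\min\{1,T|\lam(t)|^n\})$. Summing over $n$, we see that $N_T$ is $O(T^{2\eps})$-Lipschitz in $p$.

\emph{The exceptional set.} Let $E_T$ be the set of $t\in\frac12B$ such that $N_T(t,p)>T^{(\alpha-d)/q}$ for some $p\in\Nk$. This threshold exceeds $T^{-\eps}$. For large $T$, the inequality therefore persists, up to a factor $2$, when $t$ moves by $T^{-1-3\eps}$ and $p$ by $T^{-4\eps}$. Apply Proposition \ref{prop:moment} at each point of a $T^{-4\eps}$-net of $\Nk$. It follows that the number of disjoint balls of radius $T^{-1-3\eps}$ centred in $E_T$ is at most
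\[
C\,T^{4\eps\#\Lambda}\cdot T^{-d+\eps}\cdot T^{d-\alpha}\cdot T^{d(1+3\eps)}\le C\,T^{d-\alpha+C'\eps},\qquad C'=4\#\Lambda+7.
\]
Hence $\dim_H(\limsup_jE_{2^j})\le d-\alpha+C'\eps$.

Let $t\in\frac12B$ lie outside this set, let $p\in\Nk$, and let $\alpha<\alpha'<\dim_\infty\eta$. Take a Schwartz function $\Psi$ with $\widehat\Psi=1$ on the support of $\widehat\psi$, and let $q'$ be the exponent dual to $q$. By \eqref{eq:LP}, $\|\eta*\Psi_T\|_{q'}=O(T^{(d-\alpha')/q})$. So for large dyadic $T$,
\[
\|\mu_t^p*\eta*\psi_T\|_\infty\le N_T(t,p)\,\|\eta*\Psi_T\|_{q'}=O(T^{-(\alpha'-\alpha)/q}),
\]
and $\mu_t^p*\eta$ has a H\"older density.

Countably many of the sets $\frac12B\times\Nk$ cover all regular pairs. Thus the set of $t$ at which the conclusion of the theorem fails has dimension at most $d-\alpha+C'\eps$. Let $\eps\to0$.
\end{proof}

\subsection{Proof of the moment estimate}

We will use the following bound, proved in Section \ref{subsec:flat}. It says that the sum of many velocities is almost uniformly spread, even when all the positions are prescribed.

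\begin{prop}\label{prop:flat}
Given $\eps>0$, there are arbitrarily large $k$ such that, for all sufficiently small $\delta$ and all $x_1,\dots,x_k,y\in\K$,
\[
\PP^k\Bigl(|X(W^i)-x_i|\le\delta\ \ (1\le i\le k),\ \ \Bigl|\sum_{i=1}^kY(W^i)-y\Bigr|\le\delta\Bigr)\le\delta^{dk+d-\eps}.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
We prove the bound with $3\eps$ in place of $\eps$, for small $\eps$. Take $k$ from Proposition \ref{prop:flat}, and put $q=2k$ and $\tau=\eps/(4dq)$. Below, $\sum\pm$ is a sum over $1\le i\le q$, with sign $+$ for $i\le k$ and sign $-$ for $i>k$.

\emph{Step 1: resonant tuples.} Let
\[
\mathcal R_\delta=\Bigl\{(w^1,\dots,w^q):\ \max_i|X(w^i)-X(w^q)|\le\delta,\ \Bigl|\sum\pm Y(w^i)\Bigr|\le\delta\Bigr\}.
\]
Apply Proposition \ref{prop:flat} to the first $k$ words, with the others fixed, and then \eqref{eq:frost} to the next $k-1$ words. This gives $\PP^q(\mathcal R_\delta)\le\delta^{dq-\eps-o(1)}$.

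Call $(v_1,\dots,v_q)\in(\Lambda^L)^q$ \emph{resonant} if $[v_1]\times\dots\times[v_q]$ meets $\mathcal R_{r^L}$. The product is then contained in $\mathcal R_{CLr^L}$, with $C=C(q,R)$. Hence we can fix $L$ and $\Nk$ so that
\begin{equation}\label{eq:res}
\sum_{\text{resonant}}p_{v_1}\cdots p_{v_q}\le r^{(dq-2\eps)L}\qquad(p\in\Nk).
\end{equation}
Choose $B$ so small that the family is analytic near the closure of $2B$ and, for $t\in2B$ and all words,
\begin{equation}\label{eq:ball}
|X_t-X|\le\frac{r^L}4,\qquad|\partial_tX_t-Y|\le\frac{r^L}{2q},\qquad r^{\tau/4}\le\frac{|\lam(t)|}r\le r^{-\tau/4}.
\end{equation}
Let $\omega\ge0$ be smooth, supported in $2B$, and equal to $1$ on $B$. Fix $p\in\Nk$. In the rest of the proof $T$ is large, and $O(T^{-\infty})$ means $O(T^{-N})$ for every $N$, with constants independent of $p$, of the frequency $\xi$ and of the words involved.

\emph{Step 2: wave packets.} Let $\phi$ be real, smooth, supported in the unit ball, and equal to $1$ near $0$. Put $\delta=T^{-1+\tau}$ and $\phi_\xi(x)=e^{2\pi i\la\xi,x\ra}\phi(x/\delta)$. Then
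\[
\psi_T(x)\phi(x/\delta)=\int\widehat\psi(\xi/T)\phi_\xi(x)\,d\xi,
\]
and this function differs from $\psi_T$ by $O(T^{-\infty})$ in $L^q$. By Minkowski's inequality,
\begin{equation}\label{eq:packets}
\int_B\|\mu^p_t*\psi_T\|_q^q\,dt\le CT^{dq}\sup_{T/2\le|\xi|\le2T}\int\|\mu^p_t*\phi_\xi\|_q^q\,\omega\,dt+O(T^{-\infty}).
\end{equation}
Fix such a $\xi$, and define
\[
g_u(t,x)=\int\phi_\xi(x-X_t(uw))\,dp^\N(w),\qquad I_m=\max_{|u|=m}\iint|g_u|^q\,\omega\,dx\,dt.
\]
The integral on the right of \eqref{eq:packets} is $I_0$. For every $m$ we have $I_m\le C\|\phi_\xi\|_q^q\le C\delta^d$. We claim that
\begin{equation}\label{eq:iterate}
I_m\le r^{(dq-2\eps)L}I_{m+L}+O(T^{-\infty})\qquad\text{whenever }r^m\ge T^{-1+3\tau}.
\end{equation}
Iterating this $O(\log T)$ times gives $I_0\le CT^{-(1-3\tau)(dq-2\eps)}\delta^d$. Then \eqref{eq:packets} is at most $CT^{-d+2\eps+3\tau dq+\tau d}\le CT^{-d+3\eps}$, as required.

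\emph{Step 3: proof of \eqref{eq:iterate}.} Let $|u|=m$. Since $g_u=\sum_{|v|=L}p_vg_{uv}$, the integral of $|g_u|^q\omega$ equals
\[
\sum_{v_1,\dots,v_q}p_{v_1}\cdots p_{v_q}\iint\prod_{i\le k}g_{uv_i}\prod_{i>k}\overline{g_{uv_i}}\ \omega\,dx\,dt.
\]
By H\"older's inequality each integral is at most $I_{m+L}$ in modulus. In view of \eqref{eq:res}, it remains to show that it is $O(T^{-\infty})$ when the tuple is not resonant. In that case it is an average, over $(w^1,\dots,w^q)\notin\mathcal R_{r^L}$, of
\begin{equation}\label{eq:osc}
\delta^d\int e^{-2\pi i\Theta(t)}A(t)\omega(t)\,dt,
\end{equation}
where
\begin{align*}
\Theta(t)&=\la\xi,\lam(t)^mF(t)\ra,& F(t)&=\sum\pm X_t(w^i),\\
A(t)&=\int\prod_{i=1}^q\phi(x-h_i(t))\,dx,& h_i(t)&=\delta^{-1}\lam(t)^m\bigl(X_t(w^i)-X_t(w^q)\bigr).
\end{align*}
Note that $m=O(\log T)$, and that $T^{-\tau/4}\le|\lam(t)|^m/r^m\le T^{\tau/4}$ by \eqref{eq:ball}.

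On the support of $A\omega$ we have $|h_i|\le2$, and so $|X_t(w^i)-X_t(w^q)|\le T^{-\tau}$ for all $i$. If this support is nonempty, \eqref{eq:ball} shows that the first condition defining $\mathcal R_{r^L}$ holds. Hence the second one fails, and $|F'|\ge r^L/2$ on $2B$. Moreover, $|F|\le qT^{-\tau}$ on the support. Put $H=T^{1-\tau/2}r^m\ge T^{5\tau/2}$. On the support of $A\omega$,
\[
|\nabla\Theta|=|\xi|\,|\lam(t)|^m\,\Bigl|F'+m\frac{\lam'(t)}{\lam(t)}F\Bigr|\ge c\,HT^{\tau/4}.
\]
On the other hand, derivatives of order $j\ge1$ in $t$ satisfy
\[
|\partial^jh_i|\le C_jHT^{-\tau/4}(\log T)^j,\qquad|\partial^j\Theta|\le C_jHT^{3\tau/4}(\log T)^j.
\]
Therefore $\partial^j(A\omega)=O_j(H^j)$ for all $j\ge0$, and $\partial^j\Theta=O_j(H^j)$ for $j\ge2$. In the variable $Ht$, the amplitude has bounded derivatives, the phase has bounded derivatives of order at least $2$, and the gradient of the phase is at least $cT^{\tau/4}$. Repeated integration by parts shows that \eqref{eq:osc} is $O(T^{-\infty})$.
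\end{proof}

\subsection{Velocities are not determined by positions}

The next two lemmas are the only place where (R1) and the full strength of (R2) are used.

\begin{lemma}\label{lem:graph}
There is no unit vector $\ee\in\K$ for which $\la Y,\ee\ra$ is $\PP$-almost surely a measurable function of $X$.
\end{lemma}

\begin{proof}
Suppose there is one. Conditioning on the first letter and using \eqref{eq:ss}, we see that $\la\lam Y,\ee\ra$ is also a function of $X$. Since $\lam\notin\R$ when $\K=\C$, it follows that $Y=\varphi(X)$ almost surely, for a Borel function with $|\varphi|\le R$.

Let $G$ be the graph of $\varphi$, let $Z=(X,Y)$, and let $\nu$ and $\sigma$ be the laws of $X$ and $Z$. With $M(x,y)=\lam\,(x,y+\kappa x)$, the identities \eqref{eq:ss} read $Z(uw)=Z(u)+M^{|u|}Z(w)$.

Let $\nu_{n,i}$ and $\sigma_{n,i}$ be the conditional laws given $W_n=i$. Take $K\ge1/\eps_0$ as in (R2). Each $\nu_{n,i}$ has as a convolution factor one of the $K$ absolutely continuous measures $\nu^{\N\setminus(c+K\N)}$, $0\le c<K$. Also, $\nu_{n,j}$ is a translate of $\nu_{n,i}$ by $O(r^n)$. By continuity of translation in $L^1$, we get $\|\nu_{n,i}-\nu\|\to0$ in total variation as $n\to\infty$. Lifting to $G$ gives $\|\sigma_{n,i}-\sigma\|\to0$.

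Now $\sigma_{n,j}$ is the translate of $\sigma_{n,i}$ by $M^n(Z(j)-Z(i))$, and the vectors $M^m(Z(j)-Z(i))$ generate $\Gamma$. Consequently,
\begin{equation}\label{eq:inv}
\|\sigma*\delta_{M^n\gamma}-\sigma\|\to0\qquad\text{for every }\gamma\in\Gamma.
\end{equation}

The set $\mathcal G$ of those $x$ for which $Z(u)+M^{|u|}(x,\varphi(x))\in G$ for all finite words $u$ has full $\nu$-measure. By (R1), $\Gamma$ contains a lattice of $\K^2$. By Minkowski's theorem, it has infinitely many points in every slab $\{|x|<\eps\}\times\K$. Since $\nu$ is absolutely continuous, we can therefore pick $\gamma=(\gamma_1,\gamma_2)\in\Gamma$ with
\[
|\gamma_2|>2R,\qquad\PP(X+\gamma_1\in\mathcal G)>1/2.
\]
Write $W=uw$ with $|u|=n$ large. By \eqref{eq:inv}, with positive probability both
\[
Z(u)+M^n(Z(w)+\gamma)\qquad\text{and}\qquad Z(u)+M^n\bigl(X(w)+\gamma_1,\varphi(X(w)+\gamma_1)\bigr)
\]
lie in $G$. These two points have the same first coordinate, so they coincide. Then $\gamma_2=\varphi(X(w)+\gamma_1)-Y(w)$, contradicting $|\gamma_2|>2R$.
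\end{proof}

We now make this quantitative, uniformly over all fibres of $X$. We write $D(\cdot\|\cdot)$ for relative entropy and $I(\cdot\,;\cdot)$ for mutual information.

\begin{lemma}\label{lem:nonconc}
There is $c>0$ such that, for all small $\delta$, all $x\in\K$, $y\in\R$ and all unit vectors $\ee$,
\[
\PP\bigl(|X-x|\le\delta,\ |\la Y,\ee\ra-y|\le\delta\bigr)\le\delta^{d+c}.
\]
\end{lemma}

\begin{proof}
Otherwise there are a sequence of integers $L\to\infty$ and events
\[
E=\{|X-x|\le r^L,\ |\la Y,\ee\ra-y|\le r^L\},\qquad\PP(E)\ge r^{dL+o(L)},
\]
where $x,y,\ee$ depend on $L$. Let $V$ be a word with law $\beta=\PP(\cdot\,|E)$. Then $D(\beta\|\PP)\le d\chi L+o(L)$.

\emph{Most tails of $V$ are generic.} Fix $h\ge1$, and take $K\ge h/\eps_0$ as in (R2). For $0\le b<K$, let $\mathcal I_b$ be the union of the blocks $[m,m+h)$, $m\in b+K\N$. The complement of $\mathcal I_b$ contains a $K$-periodic set $J$ of density $1-h/K$. Hence
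\[
\PP\bigl(E\,\big|\,W|_{\mathcal I_b}\bigr)\le\sup_z\nu^J(B(z,r^L))\le r^{dL-o(L)}.
\]
So the law of $V|_{\mathcal I_b}$ has density at most $e^{o(L)}$ with respect to the product measure. Relative entropy with respect to a product measure is superadditive. Summing over $b$, we obtain
\[
\sum_{m\ge0}D\bigl(\operatorname{law}(V_{[m,m+h)})\,\|\,p_0^h\bigr)=o(L).
\]
This remains true if $h\to\infty$ slowly enough with $L$. By Pinsker's inequality, there are sets $\mathcal M_L\subset[0,L-\sqrt L]$ of cardinality $L-o(L)$ such that, for any choice of $m=m(L)\in\mathcal M_L$, the tail $V_{[m,\infty)}$ converges in law to $W$.

\emph{The past carries little information.} Fix $\ell\ge1$. By the chain rule,
\[
\sum_{m\in\ell\N}I(V_{[m,m+\ell)};V_{[0,m)})\le D(\beta\|\PP).
\]
We can therefore choose $m\in\mathcal M_L$ with $I(V_{[m,m+\ell)};V_{[0,m)})\le d\chi\ell+o(1)$.

Write $V=uw$ with $|u|=m$, and put $\ee'=\overline\lam^{\,m}\ee/r^m$. By \eqref{eq:ss} and the definition of $E$, the pair $(X(w),\la Y(w),\ee'\ra)$ is within $O(Lr^{L-m})=o(1)$ of a function of $u$. Pass to a subsequence along which $\ee'$ converges to some $\ee_\ell$. Mutual information does not increase when $u$ is replaced by a function of $u$, and it is lower semicontinuous under convergence in law. Thus, under $\PP$,
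\[
I\bigl(W_{[0,\ell)};(X,\la Y,\ee_\ell\ra)\bigr)\le d\chi\ell.
\]

On the other hand, $X$ is bounded and has an $L^2$ density, so its differential entropy $h(X)$ is finite. Therefore
\[
I(W_{[0,\ell)};X)=h(X)-h(\lam^\ell X)=d\chi\ell.
\]
It follows that $W_{[0,\ell)}$ and $\la Y,\ee_\ell\ra$ are conditionally independent given $X$. Hence $\EE[\la Y,\ee_\ell\ra|X]=\EE[\la Y,\ee_\ell\ra|X,W_{[0,\ell)}]$, and the right-hand side is within $O(\ell r^\ell)$ of $\la Y,\ee_\ell\ra$. Any limit point of $(\ee_\ell)$ now contradicts Lemma \ref{lem:graph}.
\end{proof}

We will use the lemma in the following form. Fix $\tau\in(0,1)$ and $C>0$, and let $\rho=r^\ell$ with $\ell\to\infty$. Then, uniformly in $x,y,\ee$,
\begin{equation}\label{eq:twoscale}
\sum\bigl\{\PP[v]:\ |v|=\ell,\ [v]\text{ meets }\{|X-x|\le\rho,\ |\la Y,\ee\ra-y|\le C\rho^\tau\}\bigr\}\le\rho^{d+c\tau-o(1)}.
\end{equation}
Indeed, let $m=\lfloor\tau\ell\rfloor$. By Lemma \ref{lem:nonconc} with $\delta=O(mr^m)$, the possible prefixes of length $m$ have total weight at most $r^{(d+c)m-o(\ell)}$. Given the prefix, the possible continuations have total weight at most $r^{d(\ell-m)-o(\ell)}$, by \eqref{eq:frost}.

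\subsection{Sums of velocities}\label{subsec:flat}

It is a familiar principle that repeated convolution flattens a measure which is not concentrated near hyperplanes at most scales; see \cite{Hochman14,RossiShmerkin,Khalil}. We need a version for conditioned measures, and give a direct proof. As in \cite{Hochman14}, the gain at each scale comes from the spreading of a sum of many independent terms.

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Assume $\eps<1$ and put $\tau=\eps/10$. Let $\ell$ be large in terms of $\tau$, and put $\rho=r^\ell$ and $k=\lceil\rho^{-2}\rceil$. Let $n\to\infty$ and $L=n\ell$. A ball of radius $\rho^n$ is covered by $O(L^d)$ balls of radius $\rho^n/L$. So it suffices to prove that the event
\[
F=\Bigl\{|X(W^i)-x_i|\le\rho^n/L\ \ (1\le i\le k),\ \ \Bigl|\sum_iY(W^i)-y\Bigr|\le\rho^n\Bigr\}
\]
satisfies
\begin{equation}\label{eq:goal}
-\log\PP^k(F)\ge(dk+d-8\tau)\chi L-o(n).
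\end{equation}
We may assume that $-\log\PP^k(F)\le(dk+d)\chi L$. Let $\mathbb Q=\PP^k(\cdot\,|F)$, let $\beta_1,\dots,\beta_k$ be its marginals, and let $\mathbb B=\beta_1\times\dots\times\beta_k$. Then
\begin{equation}\label{eq:split}
-\log\PP^k(F)=D(\mathbb Q\|\mathbb B)+\sum_iD(\beta_i\|\PP).
\end{equation}
By \eqref{eq:frost}, $D(\beta_i\|\PP)\ge d\chi L-o(n)$. Hence \eqref{eq:goal} will follow once we show that $D(\mathbb Q\|\mathbb B)\ge(d-8\tau)\chi L-o(n)$.

\emph{Step 1: a martingale.} Fix $i$ and write $\beta=\beta_i$. Let $\Fk_j$ be generated by the first $j\ell$ letters, and let $Y_j=\EE_\beta[Y|\Fk_j]$. For $|u|=m=j\ell\le L$, put
\[
x_u=\lam^{-m}(x_i-X(u)),\qquad y_u=Y(u)+m\kappa(x_i-X(u)).
\]
By \eqref{eq:ss}, $\beta$-almost every word $uw$ satisfies
\begin{equation}\label{eq:tail}
|X(w)-x_u|\le\rho^{n-j},\qquad|Y(uw)-y_u-\lam^mY(w)|\le R\rho^n.
\end{equation}
Hence $|Y-Y_j|\le4R\rho^j$ for $j\le n$. The increments $\zeta_j=\rho^{-j}(Y_{j+1}-Y_j)$, $j<n$, therefore satisfy $|\zeta_j|\le4R$.

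\emph{Step 2: most increments are non-degenerate.} Let $j<n$. Call a prefix $u$ of length $j\ell$ \emph{flat} if $\EE_\beta[\la\zeta_j,\ee\ra^2\,|\,u]\le\rho^{4\tau}$ for some unit vector $\ee$. Let $\beta_u$ be the conditional law of the next $\ell$ letters. In this step $o_\ell(1)$ denotes a quantity that tends to $0$ as $\ell\to\infty$, uniformly in $n$, $u$ and $\beta$.

By \eqref{eq:tail} and \eqref{eq:frost}, $\beta_u$ is carried by a set of $p_0^\ell$-measure at most $\rho^{d-o_\ell(1)}$. If $u$ is flat, then $|\la\zeta_j,\ee\ra|\le\rho^\tau$ with $\beta_u$-probability at least $1-\rho^{2\tau}$. By \eqref{eq:tail},
\[
\rho^{-j}\lam^mY(w)=\rho^{-j}(Y_j-y_u)+\zeta_j+O(\rho),
\]
and $|\rho^{-j}\lam^m|=1$. So by \eqref{eq:twoscale}, the blocks with $|\la\zeta_j,\ee\ra|\le\rho^\tau$ have $p_0^\ell$-measure at most $\rho^{d+c\tau-o_\ell(1)}$. Using the inequality $D(\theta\|\theta')\ge\theta(A)\log(1/\theta'(A))-\log2$, we conclude that
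\[
D(\beta_u\|p_0^\ell)\ge\bigl(d+c\tau\mathbf 1_{\{u\text{ flat}\}}-o_\ell(1)\bigr)\chi\ell.
\]
Let $f_i$ be the $\beta_i$-expected number of $j<n$ for which the prefix of length $j\ell$ is flat. The chain rule gives $D(\beta_i\|\PP)\ge(dn+c\tau f_i-o_\ell(1)n)\chi\ell$. Since $\sum_iD(\beta_i\|\PP)\le(dk+d)\chi\ell n$, we obtain
\[
\frac1k\sum_if_i\le\frac{d/k+o_\ell(1)}{c\tau}\,n\le\frac{\tau n}2
\]
for large $\ell$.

Given a $k$-tuple of words, call $j<n$ \emph{good} if, for at least $k/2$ indices $i$, the $i$-th prefix of length $j\ell$ is not flat for $\beta_i$. Let $G$ be the number of good $j$. Since the marginals of $\mathbb Q$ are the $\beta_i$,
\begin{equation}\label{eq:good}
\EE_{\mathbb Q}G\ge(1-\tau)n.
\end{equation}

\emph{Step 3: the gain at a good scale.} We now work under $\mathbb B$, with $\Fk_j$ generated by the prefixes of all $k$ words. Superscripts indicate the word, and constants $C$ depend only on $R$. Put
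\[
z_j=\frac{\sum_iY_j^i-y}{\sqrt k\,\rho^j},\qquad\Sigma_j=\frac1{\sqrt k}\sum_i\zeta^i_j,\qquad\text{so that}\quad z_{j+1}=\frac{z_j+\Sigma_j}\rho.
\]
Given $\Fk_j$, the $\zeta_j^i$ are independent, centred, and bounded by $4R$. By Hoeffding's inequality,
\begin{equation}\label{eq:hoeff}
\mathbb B(|\Sigma_j|>a\,|\,\Fk_j)\le Ce^{-a^2/C}\qquad(a>0).
\end{equation}
If the $i$-th prefix is not flat, the conditional characteristic function of $\zeta^i_j$ has modulus at most $\exp(-\rho^{4\tau}|\xi|^2/4)$ for $|\xi|\le1/(8R)$. This follows by symmetrizing and using $\cos x\le1-x^2/4$ for $|x|\le1$. Since $\sqrt k\rho\le2$, Esseen's concentration inequality \cite[Lemma 7.17]{TaoVu} shows that for good $j$,
\begin{equation}\label{eq:esseen}
\sup_z\mathbb B(|\Sigma_j-z|\le\rho\,|\,\Fk_j)\le C(k\rho^{4\tau})^{-d/2}\le C\rho^{d-4\tau}.
\end{equation}

As $\rho\le1/2$, we have
\[
|z_j|-|z_{j+1}|\le|\Sigma_j|-\frac{|z_j+\Sigma_j|}{2\rho}.
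\]
By \eqref{eq:hoeff}, $\EE_{\mathbb B}[e^{|z_j|-|z_{j+1}|}|\Fk_j]\le C$ for every $j$. For good $j$, we split according to whether $e^{|\Sigma_j|}\le\rho^{-\tau}$. Summing \eqref{eq:esseen} over a grid of mesh $\rho$ bounds the first part by $C\rho^{d-5\tau}$. By \eqref{eq:hoeff}, the second part is at most $\rho^d$ when $\ell$ is large. Multiplying these conditional estimates gives
\[
\EE_{\mathbb B}\exp\bigl((d-5\tau)\chi\ell\,G-|z_n|\bigr)\le C^n.
\]

Finally, we use the inequality $D(\mathbb Q\|\mathbb B)\ge\EE_{\mathbb Q}\Phi-\log\EE_{\mathbb B}e^\Phi$. On $F$ we have $|z_n|\le5R\sqrt k$. Together with \eqref{eq:good}, this yields
\[
D(\mathbb Q\|\mathbb B)\ge(d-5\tau)(1-\tau)\chi\ell n-n\log C-5R\sqrt k.
\]
If $\ell$ is so large that $\log C\le\tau\chi\ell$, the right-hand side is at least $(d-8\tau)\chi L-o(n)$. This proves \eqref{eq:goal}.
\end{proof}

\section{H\"older continuity: Proofs of Theorems \ref{thm:B} and \ref{thm:C}}\label{sec:proofs}

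\subsection{$L^q$ dimensions and Fourier decay}

Here we collect the known results from which (R2) will follow. Let $\Delta_n(\lam,\bba)$ be the minimum of $|\sum_{j<n}\lam^j(a_{v_j}-a_{v'_j})|$ over $v\ne v'\in\Lambda^n$. This is non-increasing in $n$. The IFS is \emph{exponentially separated} if $\Delta_n\ge c^n$ for some $c>0$ and infinitely many $n$. For fixed distinct digits, this holds for all $\lam\in\D$ outside a set of zero Hausdorff dimension \cite[Proposition 3.2]{SS16b}.

Write $\dim_q\mu$ for the $L^q$ dimension of $\mu$. It does not decrease under convolution, and $\dim_\infty\mu\ge\inf_{q>1}\dim_q\mu$; see \cite[Lemma 1.7]{Shmerkin19}. We state only the lower bounds that we need, using $\sum_ip_i^q\le(\max_i p_i)^{q-1}$.

\begin{thm}\label{thm:Lq}
Let $\mu=\nu^p_{\lam,\bba}$ come from an exponentially separated IFS, and let $q>1$.
\begin{enumerate}
\item[(i)] {\rm(\cite[Theorem 1.11]{Shmerkin19}, \cite[Corollary 1.12]{CorsoShmerkin})} If $\K=\R$ and $\lam\in(0,1)$, or if $\K=\C$ and $\arg\lam\notin\pi\Q$, then $\dim_q\mu\ge\min\{d,s_\infty(\lam,p)\}$.
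\item[(ii)] {\rm(\cite[Theorem 1.9]{CorsoShmerkin})} If $\K=\C$ and $\lam\in(0,1)$, then either $\dim_q\mu\ge s_\infty(\lam,p)$, or $\dim_q\mu\ge1+\dim_q\Pi\mu$ for some orthogonal projection $\Pi$ onto a line.
\end{enumerate}
\end{thm}

A measure has \emph{power Fourier decay} if $\widehat\mu(\xi)=O(|\xi|^{-\gamma})$ for some $\gamma>0$. The next results are versions of the argument of Erd\H{o}s \cite{Erdos40} and Kahane \cite{Kahane71}.

\begin{thm}\label{thm:EK}
Let $\lam$ range over $(0,1)$ if $\K=\R$, and over $\D\setminus\R$ if $\K=\C$.
\begin{enumerate}
\item[(i)] {\rm(\cite[Proposition 2.3]{Shmerkin14}, \cite[Theorem D(i)]{SS16b})} For fixed $\bba$ with distinct entries and $\lam$ outside a zero-dimensional set, $\nu^p_{\lam,\bba}$ has power Fourier decay for all $p$.
\item[(ii)] {\rm(\cite[Proposition 3.1]{SS16a}, \cite[Theorem D(ii)]{SS16b})} For fixed $\lam$ and $t\in\K$ outside a zero-dimensional set, $\nu^p_{\lam,\bba}$ has power Fourier decay for all $p$, provided $\bba$ contains three digits $a,\,a+a',\,a+ta'$ with $a'\ne0$.
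\end{enumerate}
\end{thm}

Call $(\lam,\bba)$ \emph{typical} if there is an integer $b\ge1$ such that the following hold for every $K\ge1$ coprime to $b$ and every $p$:
\begin{enumerate}
\item[(T1)] $\dim_\infty\nu^J\ge\min\{d,\dens(J)s_\infty(\lam,p)\}$ for all $K$-periodic $J$;
\item[(T2)] $\nu^p_{\lam^K,\bba}$ has power Fourier decay, and $\lam^K\notin\R$ if $\K=\C$.
\end{enumerate}

\begin{prop}\label{prop:typical}
In Theorem \ref{thm:B}, the pair $(\lam,\bba)$ is typical for all $\lam\in\Omega$ outside a zero-dimensional set. In Theorem \ref{thm:C}, the pair $(\lam,(a_i+ta_j)_{i,j\in\Lambda})$ is typical for all $t$ outside a zero-dimensional set.
\end{prop}

\begin{proof}
If $J\ne\emptyset$ is $K$-periodic, then $\nu^J$ is self-similar with ratio $\lam^K$, and its value of $s_\infty$ is $\dens(J)s_\infty(\lam,p)$. Its IFS inherits exponential separation from the original one. So, when $\K=\R$ or $\arg\lam\notin\pi\Q$, the first claim follows with $b=1$ from Theorem \ref{thm:Lq}(i) and from Theorem \ref{thm:EK}(i), applied to all powers of $\lam$.

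The second claim follows in the same way, using Theorem \ref{thm:EK}(ii). Exponential separation for $t$ outside a zero-dimensional set is shown in the proof of \cite[Proposition 3.4]{SS16b}, as follows. The open set condition gives $\Delta_n(\lam,\bba)\ge c^n$ for all $n$. So if $\eps<c$ and $\Delta_n<\eps^n$ for the new digits, then $t$ is within $(\eps/c)^n$ of one of at most $(\#\Lambda)^{4n}$ points.

It remains to treat real digits and $\lam=r\omega$, where $\omega\notin\R$ is a root of unity. There are countably many $\omega$, so we fix one. Let $b\ge2$ be minimal with $\omega^b\in\R$. Condition (T2) holds outside a zero-dimensional set, as before. We may also assume exponential separation. We need to verify (T1).

Let $\mathcal Q_{n,j}$ be the set of nonzero polynomials of degree less than $n$, with coefficients of the form $a_i-a_{i'}$, whose lowest exponent is congruent to $j$ modulo $b$. We claim that for $r$ outside a zero-dimensional set there is $c>0$ such that, for all large $n$,
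\begin{equation}\label{eq:area}
\bigl|\Im\bigl(P(\lam)\overline{Q(\lam)}\bigr)\bigr|\ge c^n\qquad(P\in\mathcal Q_{n,j},\ Q\in\mathcal Q_{n,j'},\ j\not\equiv j').
\end{equation}
Indeed, as a polynomial in $r$, the imaginary part is $r^mf(r)$ with $m<2n$. Here $|f(0)|$ is bounded below because $j\not\equiv j'$, and the $i$-th coefficient of $f$ is $O(i+1)$. Fix a compact interval in $(0,1)$. By Jensen's formula and Harnack's inequality, there is $N$, independent of $f$, such that the part of the interval where $|f|<\delta$ is covered by $N$ intervals of length $O(\delta^{1/N})$. There are at most $(\#\Lambda)^{4n}$ pairs $(P,Q)$. So the set of $r$ in the interval at which \eqref{eq:area} fails for infinitely many $n$ has dimension $O(1/\log(1/c))$ as $c\to0$. The claim follows.

Assume \eqref{eq:area}, and let $\Pi=\la\cdot,\ee\ra$. We have $|\Im(z\overline{z'})|\le|z||\Pi z'|+|z'||\Pi z|$. Hence, for each large $n$, at most one class $\mathcal Q_{n,j}$ contains a polynomial with $|\Pi P(\lam)|<(c/2)^n$. So there is a residue $j$ such that, for infinitely many $n$, none of the other classes contains such a polynomial.

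Let $J\ne\emptyset$ be $K$-periodic with $K$ coprime to $b$, and put $J'=J\setminus(j+b\N)$ and $x=\dens(J)s_\infty(\lam,p)$. Then $\dens(J')\ge\frac12\dens(J)$. By the choice of $j$, the measure $\Pi\nu^{J'}$ comes from an exponentially separated IFS on the line, with ratio $\lam^{2bK}\in(0,1)$. Theorem \ref{thm:Lq}(i) gives
\[
\dim_q\Pi\nu^J\ge\dim_q\Pi\nu^{J'}\ge\min\{1,x/2\}.
\]
This holds for every $\Pi$. Applying Theorem \ref{thm:Lq}(ii) to $\nu^J$, viewed with ratio $\lam^{2bK}$, we get
\[
\dim_q\nu^J\ge\min\{x,\,2,\,1+x/2\}=\min\{2,x\}
\]
for all $q>1$. This proves (T1).
\end{proof}

The following lemma is the convolution argument of \cite{Shmerkin14,SS16a}.

\begin{lemma}\label{lem:Lq}
Let $(\lam,\bba)$ be typical, and let $J$ be $K$-periodic with $K$ coprime to $b$. If $\dens(J)s_\infty(\lam,p)>d$, then $\nu^J$ has a density in $L^q$ for all finite $q$.
\end{lemma}

\begin{proof}
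Remove from $J$ one residue class modulo $K'$, where $K'$ is a large multiple of $K$ coprime to $b$. This writes $\nu^J=\mu*\eta$, where $\dim_\infty\mu=d$ by (T1), and $\widehat\eta(\xi)=O(|\xi|^{-\gamma})$ by (T2). By \eqref{eq:LP} and Plancherel's theorem,
\[
\|\nu^J*\psi_T\|_\infty\le T^{o(1)},\qquad\|\nu^J*\psi_T\|_2\le T^{-\gamma+o(1)}.
\]
Interpolate, and sum over dyadic $T$.
\end{proof}

\subsection{Proofs of main results}

\begin{proof}[Proof of Theorems \ref{thm:B} and \ref{thm:C}]
We treat both families together, and denote them by $(\lam(t),\bba(t))$. In Theorem \ref{thm:B}, $\lam(t)=t$ and the digits are fixed. In Theorem \ref{thm:C}, $\lam$ is fixed, the digits are $a_i+ta_j$, and the weights are $p_ip_j$, so that $s_\infty$ is doubled. In both cases we consider parameters with $s_\infty\ge s$.

Fix $0<\alpha<s-d$. For integers $1\le K_1<K$, let $J_0$ consist of the residue classes $0,\dots,K_1-1$ modulo $K$. The measures $\mu_t=\nu^{J_0}$ form an analytic family of self-similar measures, with alphabet the words of length $K_1$ and with ratio $\lam(t)^K$. Let $E(K,K_1)$ be the exceptional set given by Theorem \ref{thm:D} for this family. Let $E$ be the union of all these sets and of the zero-dimensional set from Proposition \ref{prop:typical}. Then $\dim_HE\le d-\alpha$.

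Let $t\notin E$ and $s_\infty\ge s$. Choose $K$ coprime to $b$, and $K_1$, so that $\vartheta=K_1/K$ satisfies
\[
\vartheta s>d,\qquad(1-\vartheta)s>\alpha.
\]
Our measure equals $\mu_t*\eta$ with $\eta=\nu^{\N\setminus J_0}$, and $\dim_\infty\eta>\alpha$ by (T1). It remains to check that the parameter is regular for the family $\mu_t$.

For (R2), choose $\eps_0$ with $(1-\eps_0)\vartheta s>d$, and let $K'$ be coprime to $b$. A $K'$-periodic set of blocks of density at least $1-\eps_0$ corresponds to a $KK'$-periodic subset of $J_0$ of density at least $(1-\eps_0)\vartheta$. So Lemma \ref{lem:Lq} applies.

For (R1), put $z=\lam(t)^K$, which is non-real when $\K=\C$, by (T2). Let $a\neq0$ be a difference of two entries of the fixed vector $\bba$. In Theorem \ref{thm:B}, the functions $g$ in (R1) include $at^{Kn}$, $n\in\N$. So the real span of $\Gamma$ contains
\[
\bigl\{a\,\bigl(P(z),Kt^{K-1}P'(z)\bigr):\ P\in\R[x]\bigr\},
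\]
which is all of $\K^2$ by Hermite interpolation. In Theorem \ref{thm:C}, the functions $g$ include $az^n$ and $atz^n$. They give the vectors $az^n(1,0)$ and $az^n(t,1)$, which again span $\K^2$ over $\R$.

By Theorem \ref{thm:D}, $\mu_t*\eta$ has a H\"older continuous density. Thus the set $E_s$ of parameters at which the conclusion fails has dimension at most $d-\alpha$. Letting $\alpha\to s-d$ gives $\dim_HE_s\le2d-s$. As $2d-s<d$, the union of the sets $E_s$ over rational $s$ is Lebesgue null, which gives the last claim of Theorem \ref{thm:B}.
\end{proof}

Theorem \ref{thm:A} is the case $\bba=(-1,1)$, $p=(\frac12,\frac12)$, $s=\log2/\log(1/r)$ of Theorem \ref{thm:B}. For the statement about $A_\lam$, note that the support of a measure with a continuous density $f$ is the closure of the open set $\{f>0\}$.

\section{Further results}

\subsection{Sums of self-similar sets}

For sets, neither homogeneity nor separation is needed. Positive Lebesgue measure of the sums below was obtained in \cite[Theorem E]{SS16a}.

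\begin{cor}
Let $A\subset\R$ be a self-similar set with $\dim_HA>1/2$. Then $A+tA$ contains an interval for all $t$ outside a set of Hausdorff dimension at most $2-2\dim_HA$.
\end{cor}

\begin{proof}
By \cite[Lemma 3.6]{Orponen12} and \cite[Proposition 6]{PeresShmerkin09}, $A$ contains attractors of homogeneous systems with the open set condition, of dimension arbitrarily close to $\dim_HA$. Passing to the second iterate makes the ratio positive. Apply Theorem \ref{thm:C} to these systems, with equal weights.
\end{proof}

\subsection{A zero-dimensional exceptional set?}\label{subsec:zero}

It is natural to expect that the sets $E_s$ in Theorems \ref{thm:B} and \ref{thm:C} can be taken of dimension zero for every $s>d$. We have proved this only for $s=2d$.

The loss arises as follows. Proposition \ref{prop:moment} says, roughly, that the pairs $(t,x)$ at which $\mu_t$ fails to be H\"older form a set of dimension at most $d$. A parameter is exceptional only if its fibre in this set has dimension at least $\dim_\infty\eta$, and the letters left over for $\eta$ provide only $s-d$.

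The exponent in Proposition \ref{prop:moment} cannot be improved in general. Let $\nu$ be the self-similar measure with ratio $1/3$, digits $0,2$ and equal weights, and let $\mu_t=\nu*S_t\nu$. Every interval $B$ contains a rational $m/m'$. For integers $j$ we have $|\widehat\nu(3^nj)|=|\widehat\nu(j)|>0$. So there is $c>0$ such that $|\widehat{\mu_t}(3^nm')|\ge c$ whenever $|t-m/m'|\le c3^{-n}$. Hence $\int_B\|\mu_t*\psi_T\|_q^q\,dt\ge c_qT^{-1}$ along a sequence $T\to\infty$, for every $q$. A zero-dimensional bound will therefore need an ingredient beyond this moment estimate.

\end{document}
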